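\documentclass[12pt,oneside,a4paper]{amsart}
\usepackage{amssymb}
\renewcommand{\epsilon}{\varepsilon}
\newtheorem{lemma}{Lemma}
\newtheorem{theorem}{Theorem}
\newtheorem{definition}{Definition}
\newtheorem{remark}{Remark}
\newcommand{\R}{\mathbf{R}}
\newcommand{\E}{\mathcal{E}}
\newcommand{\B}{\mathcal{B}}
\newcommand{\sA}{\mathsf{A}}
\newcommand{\sB}{\mathsf{B}}

\title[Schauder theory for GJEs]{Interior Schauder theory for generated Jacobian equations under Loeper's maximum principle}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}
\begin{abstract}
We study generated Jacobian equations whose generating function is only $C^2$ and satisfies Loeper's maximum principle, the derivative-free form of A3w. For positive continuous data, Aleksandrov solutions are $C^{1,\gamma}$ for every $\gamma<1$ near each point of strict $g$-convexity. If the generating function is $C^{2,\alpha}$, they are $C^2$ there for Dini data and $C^{2,\alpha}$ for $C^\alpha$ data. The second result was known for $C^4$ generating functions satisfying A3. Both results appear to be new even for optimal transport.
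\end{abstract}
\maketitle
\setcounter{tocdepth}{1}
\tableofcontents

\section{Introduction}

A generated Jacobian equation (GJE) is a prescribed Jacobian equation
\begin{equation}\label{eq:gje}
 |\det DY(\cdot,u,Du)|=\psi(\cdot,u,Du)\quad\text{in }\Omega\subset\R^n,
\end{equation}
whose vector field $Y$ comes from a scalar generating function $g$. Trudinger \cite{T14} isolated this class in order to treat near-field optics. It contains the Monge--Amp\`ere equation and the equations of optimal transport. Section \ref{sec:defs} gives the definitions and ends with our theorems.

Caffarelli \cite{C} proved that strictly convex solutions of the Monge--Amp\`ere equation are $C^{1,\gamma}$ for all $\gamma<1$ when the data is positive and continuous, and $C^{2,\alpha}$ when it is also $C^\alpha$. Liu, Trudinger, and Wang \cite{LTW} obtained the second derivative result for $C^4$ transport costs satisfying the condition A3 of \cite{MTW}. Rankin \cite{R} extended it to $C^4$ generating functions satisfying A3, and his theorem is our starting point. In optimal transport A3 can be relaxed to A3w by \cite[Remark 4.1]{LTW} and \cite{FKM}. For GJEs satisfying A3w, classical regularity is known for twice differentiable data \cite{T21}. See also \cite{LTW15} for continuous densities and \cite{HW} for boundary regularity under A3.

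All these results for general costs and generating functions require at least four derivatives of $g$. Yet the equation contains only two, and A3w has a formulation without derivatives, Loeper's maximum principle \cite{Lo,LT}. For $C^2$ generating functions, Guillen and Kitagawa \cite{GK} proved $C^{1,\beta}$ regularity for some $\beta>0$ under a quantitative form of this principle. With no such condition, smoothness is known outside a closed null set \cite{DF,Jh}. Here we prove Caffarelli's conclusions under Loeper's principle alone, with $g\in C^2$ for the first and $g\in C^{2,\alpha}$ for the second.

The main task is to replace Pogorelov's estimate, which is no longer available. On a normalized section the generating function may be far from bilinear. However, it is almost invariant under translations no longer than the shortest axis of the section, and Loeper's quasiconvexity improves to almost convexity. These two facts yield a local maximum principle for second differences. We prove it through a semi-discrete transport problem, with the Brunn--Minkowski inequality taking the place of the concavity of the Monge--Amp\`ere operator. It follows that sections are nearly round, after which the equation is a perturbation of the Monge--Amp\`ere equation.

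Several ingredients are adapted from earlier work. The convexity of sections in suitable coordinates and the Aleksandrov-type estimates come from \cite{Liu,FKM,GK}; we reprove them under our hypotheses. Jeong \cite{Je} derived quantitative quasiconvexity from Loeper's principle for costs of low regularity. Convex combinations of $c$-convex functions were used in \cite{FKM2}, and the Brunn--Minkowski inequality was applied to discrete Monge--Amp\`ere equations in \cite{NZ}. Our contact set argument is modelled on \cite{CG,S}, and the final perturbation on \cite{C,JW,DF}.

\section{Generating functions and Loeper's maximum principle}\label{sec:defs}

\begin{definition}
A generating function is a function $g$ satisfying A0, A1, and A2 below.
\end{definition}

\textbf{A0.} $g\in C^2(\Gamma)$, where $\Gamma=\{(x,y,z);\,x\in U,\ y\in V,\ z\in I_{x,y}\}$ is open, $U,V\subset\R^n$ are domains, and each $I_{x,y}$ is an interval.

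\textbf{A1.} The map $(x,y,z)\mapsto(x,g,g_x)$ is injective on $\Gamma$. We denote its image by $\mathcal U$ and its inverse by $(x,s,p)\mapsto(x,Y(x,s,p),Z(x,s,p))$.

\textbf{A2.} On $\Gamma$ we have $g_z<0$ and $\det E\ne0$, where $E=g_{xy}-g_z^{-1}g_{xz}\otimes g_y$.

Thus $\mathcal U$ is open, $Y,Z\in C^1(\mathcal U)$, and $Y_p=E^{-1}$. The functions $g(\cdot,y,z)$ are called $g$-affine, and two of them with the same $y$ are \emph{shifts} of each other. The $g$-affine function with value $s$ and slope $p$ at $x$ is
\[ m_{x,s,p}:=g(\cdot,Y(x,s,p),Z(x,s,p)).\]
Fix a domain $\Omega\subset U$ and an open interval $J$. Loeper's maximum principle is the following condition.

\textbf{LMP.} For $x\in\Omega$ and $s\in J$ the set $\mathcal P_{x,s}=\{p;(x,s,p)\in\mathcal U\}$ is convex, the functions $m_{x,s,p}$ with $p\in\mathcal P_{x,s}$ are defined on $\Omega$, and for each $x'\in\Omega$ the function $p\mapsto m_{x,s,p}(x')$ has convex sublevel sets.

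When $g\in C^4$ and the domains satisfy the usual convexity conditions, A3w, and hence A3, implies LMP \cite{T21,GK}.

\begin{definition}
A $g$-support of $u:\Omega\to J$ at $x$ is a function $g(\cdot,y,z)$ that is at most $u$ in $\Omega$ and equals $u$ at $x$. The set of such $y$ is $Yu(x)$. A continuous $u$ is $g$-convex if it has a $g$-support at every point, and the triples $(x,y,z)$ can be chosen in a compact subset of $\Gamma$ when $x$ ranges over a compact subset of $\Omega$. We write $\Omega_s$ for the set of points of strict $g$-convexity, that is, points $x$ with a neighbourhood in which every $g$-support at $x$ meets $u$ only at $x$.
\end{definition}

The compactness requirement is automatic when $u\in C^1$. A $g$-convex function is locally semiconvex, and its subdifferential $\partial u(x)$ is the convex hull of limits of slopes of supports. So LMP implies
\begin{equation}\label{eq:locglob}
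 m_{x,u(x),p}\text{ is a $g$-support at $x$ for every }p\in\partial u(x).
\end{equation}
In particular, a $g$-affine function touching $u$ locally from below is a support.

\begin{definition}
Let $\psi$ be positive and continuous on $\mathcal U$. A $g$-convex function $u$ is an Aleksandrov solution of \eqref{eq:gje} if $|Yu(F)|=\int_F f$ for all Borel $F\subset\Omega$, where $f:=\psi(\cdot,u,Du)$.
\end{definition}

The function $f$ is defined almost everywhere and lies locally between positive constants. We call $\psi$ locally Dini continuous if its modulus of continuity $\omega$ on each compact set satisfies $\int_0^1\omega(r)r^{-1}\,dr<\infty$.

\subsection{Statement of the theorems}

\begin{theorem}\label{thm:1}
Let $g$ be a generating function satisfying LMP, let $\psi$ be positive and continuous, and let $u$ be an Aleksandrov solution of \eqref{eq:gje}. Then $\Omega_s$ is open and $u\in C^{1,\gamma}_{\rm loc}(\Omega_s)$ for every $\gamma<1$.
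\end{theorem}

\begin{theorem}\label{thm:2}
Assume in addition that $g\in C^{2,\alpha}_{\rm loc}(\Gamma)$ for some $\alpha\in(0,1)$. If $\psi$ is locally Dini continuous, then $\Omega_s$ is the largest open set on which $u$ is $C^2$. If $\psi\in C^\alpha_{\rm loc}(\mathcal U)$, then $u\in C^{2,\alpha}_{\rm loc}(\Omega_s)$.
\end{theorem}

\begin{remark}
Under A3 solutions are strictly $g$-convex \cite[Lemma 4.1]{T21}. Then $\Omega_s=\Omega$ and we recover \cite[Theorem 2]{R}. Without A3, strict $g$-convexity holds for the second boundary value problem with a $g^*$-convex target, under the hypotheses of \cite[Theorem 2.3]{GK} or \cite[Theorem 1]{R23}. Our theorems then apply throughout $\Omega$.
\end{remark}

\begin{remark}
The exponents are optimal. If $g=x\cdot y-z+\varphi(x)$, then $u=|x|^2/2+\varphi$ solves \eqref{eq:gje} with $\psi=1$, so $u$ need not be smoother than $g$. Already for the Monge--Amp\`ere equation, $\gamma=1$ fails in Theorem \ref{thm:1} \cite{W}, and Pogorelov's example shows that $\Omega_s$ can be smaller than $\Omega$. For smooth costs violating A3w, smooth densities can have potentials that are not $C^1$ \cite{Lo}. We do not know whether Dini continuity of $D^2g$ suffices for the $C^2$ conclusion.
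\end{remark}

\begin{remark}
Rough examples are given by $g=x\cdot y+\varphi(x_1)\chi(y_2)-z$, with $\varphi,\chi$ arbitrary convex $C^2$ functions on $\R$. Here LMP holds because
\[ m_{x,s,p}(x')=s+p\cdot(x'-x)+[\varphi(x_1')-\varphi(x_1)-\varphi'(x_1)(x_1'-x_1)]\chi(p_2)\]
is convex in $p$.
\end{remark}

\section{Sections and a normalization lemma}\label{sec:sections}

Fix $\bar x\in\Omega_s$ and work in $\B=B_d(\bar x)$, with $d$ as small as needed. The positive constants $C,c$ may depend on $n,g,\psi,u,\bar x$, but not on $d$. We write $o(1)$ for a scalar, vector, or matrix whose norm has a bound tending to zero with $d$, uniformly in the points, heights, and functions involved. The polar of a set $K$ is $K^\circ=\{p;\,p\cdot x\le1\text{ for }x\in K\}$.

Let $N_r$ be the closed $r$-neighbourhood of the compact convex set $\partial u(\bar x)$, and fix $\rho>0$ with $N_{4\rho}\subset\mathcal P_{\bar x,u(\bar x)}$. Subgradients of $u$ in $\B$ lie in $N_{o(1)}$. Every $g$-affine function used below has values $u(\bar x)+o(1)$ in $\B$ and, except in the proof of Lemma \ref{lem:slope}, slopes in $N_{2\rho}$. So only a fixed compact subset of $\Gamma$ is involved.

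Two consequences of $g\in C^2$ will be used often. If $\tilde m$ is a shift of $m$ and $\tilde m-m=\beta$ at one point of $\B$, then
\begin{equation}\label{eq:shift}
 \tilde m-m=\beta(1+o(1)),\qquad |D\tilde m-Dm|\le C|\beta|\qquad\text{in }\B.
\end{equation}
Next let $F(x',p)=m_{x,s,p}(x')$. Since $F(x,p)=s$, $D_{x'}F(x,p)=p$, and $D_{x'}D_pF$ is continuous, for $x,x'\in\B$ we have
\begin{equation}\label{eq:mixed}
 D_{x'}D_pF=I+o(1),\qquad D_pF=x'-x+o(1)|x'-x|.
\end{equation}

\subsection{Almost convexity}

\begin{lemma}\label{lem:slope}
Let $x,x'\in\B$ and $F(p)=m_{x,s,p}(x')$. For a convex combination $p=\sum_{j\geq0}\lambda_jp_j$ of finitely many points of $N_{2\rho}$,
\[ F(p)\le\sum\lambda_jF(p_j)+o(1)(1-\lambda_0)\max_j|F(p_j)-F(p_0)|.\]
\end{lemma}
\begin{proof}
Put $\xi=x'-x$, which we may assume is nonzero, $\Delta_j=F(p_j)-F(p_0)$, and $\Delta=\max|\Delta_j|$. By \eqref{eq:mixed}, $F$ differs from a linear function by a function with Lipschitz constant $o(1)|\xi|$. Hence $F(p)-\sum\lambda_jF(p_j)\le o(1)(1-\lambda_0)|\xi|$, which suffices if $\Delta>\rho|\xi|$.

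Otherwise let $\nu=\xi/|\xi|^2$, so that $\nu\cdot DF=1+o(1)$. There are $\tau_j=\Delta_j(1+o(1))$ with $p_j-\tau_j\nu\in N_{4\rho}$ and $F(p_j-\tau_j\nu)=F(p_0)$. Put $\tau=\sum\lambda_j\tau_j$. By LMP, $F(p-\tau\nu)\le F(p_0)$. Therefore $F(p)\le F(p_0)+\tau+o(1)|\tau|$, and the claim follows since $\Delta_0=0$.
\end{proof}

Given $\bar m=g(\cdot,y,z)$ and $x_0\in\B$, the \emph{coordinates adapted to} $\bar m$ are the affine function $q$ of $(g_y/g_z)(\cdot,y,z)$ with $q(x_0)=0$ and $Dq(x_0)=I$. They exist by A2, and $Dq=I+o(1)$ in $\B$. We write $D_q$ for the gradient in these coordinates.

\begin{lemma}\label{lem:space}
Let $q$ be adapted to $\bar m$, let $m$ be $g$-affine, and put $\phi=m-\bar m$. For $x,x'\in\B$,
\[ D_q\phi(x)\cdot(q(x')-q(x))\le\phi(x')-\phi(x)+o(1)(|\phi(x)|+|\phi(x')|).\]
\end{lemma}
\begin{proof}
By \eqref{eq:shift} we may shift $m$ and assume $\phi(x)=0$. Let $F(x',p)=m_{x,\bar m(x),p}(x')$, $p_0=D\bar m(x)$, and $\xi=D\phi(x)$. Lemma \ref{lem:slope} with $p_1=p_0+\xi$ and $\lambda_1\to0$ gives
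\[ D_pF(x',p_0)\cdot\xi\le\phi(x')+o(1)|\phi(x')|.\]
The left side vanishes at $x'=x$, so by the chain rule it equals
\[ g_z(x')\Big[\frac{g_y}{g_z}(x')-\frac{g_y}{g_z}(x)\Big]\cdot Y_p\xi,\]
with $y,z$ those of $\bar m$. The bracket is linear in $q(x')-q(x)$, and the whole expression has $x'$-gradient $\xi$ at $x$. It is therefore $\frac{g_z(x')}{g_z(x)}D_q\phi(x)\cdot(q(x')-q(x))$, and the quotient is $1+o(1)$.
\end{proof}

\subsection{Geometry of sections}

Let $m_0$ be a support at $x_0$ and let $m_h$ be its shift with $m_h(x_0)=u(x_0)+h$. The section of height $h$ is
\[ S_h=S_h(x_0)=\{x\in\B;\,u<m_h\}.\]
By compactness and strict $g$-convexity at $\bar x$, there is $d'\in(0,d/2)$ such that $S_h(x_0)\subset B_{d/2}(\bar x)$ whenever $|x_0-\bar x|\le d'$ and $0<h\le d'$. We consider only such sections.

Write $S=S_h$ and let $q$ be adapted to $m_h$. If $m$ is a support at $x_1\in\partial S$, Lemma \ref{lem:space} gives
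\[ D_q(m-m_h)(x_1)\cdot(q(x')-q(x_1))<0\quad\text{for all }x'\in S.\]
So the open set $q(S)$ lies strictly on one side of a hyperplane through each of its boundary points, and is convex. By John's lemma there are $x_c\in S$ and an open ellipsoid $\E$ centred at $0$ with $\E\subset q(S)-q(x_c)\subset n\E$. After a rotation, $\E$ has semi-axes $r_1\ge\dots\ge r_n$ along the coordinate axes. Since $0\in q(S)$ we have $q(S)\subset2n\E$.

Call $x$ \emph{$\kappa$-deep} if $q(x)+\kappa\E\subset q(S)$. Suppose $\phi=m-m_h$ satisfies $\phi\le\Lambda h$ in $S$ and $\phi(x)\ge-\Lambda h$ at one $\kappa$-deep point $x$. Lemma \ref{lem:space} gives $D_q\phi(x)\in4\Lambda\kappa^{-1}h\E^\circ$. Inserting this in Lemma \ref{lem:space} bounds $\phi$ from below in $S$, and then the first argument applies at every $\kappa$-deep point. Thus, with $C=C(n,\Lambda,\kappa)$,
\begin{equation}\label{eq:harnack}
 |\phi|\le Ch\text{ in }S,\qquad D_q\phi\in Ch\E^\circ\text{ at all $\kappa$-deep points.}
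\end{equation}

\begin{lemma}\label{lem:sections}
With this notation:
\begin{enumerate}
\item $ch^{n/2}\le|\E|\le Ch^{n/2}$, and every point of $S_{h/2}$ is $c$-deep.
\item The convex set $\{p\in N_\rho;\,m_{x_0,u(x_0),p}\le m_h\text{ in }S\}$ has measure at least $ch^{n/2}$.
\item $S_h\subset B_{C_dh^\sigma}(x_0)$, where $\sigma>0$ and $C_d$ may depend on $d$.
\end{enumerate}
\end{lemma}
\begin{proof}
\textit{Step 1. [Upper bound for the volume]} Let $S'=q^{-1}(q(x_c)+\frac12\E)$. A support $m$ at a point of $S'$ satisfies \eqref{eq:harnack}. By \eqref{eq:shift}, the shift of $m$ through $(x_c,m_h(x_c))$ has its slope at $x_c$ in a fixed set of measure at most $Ch^n|\E^\circ|$. Hence $c|\E|\le|Yu(S')|\le Ch^n/|\E|$.

\textit{Step 2. [A set of slopes]} Fix $x\in S$, put $H=m_h(x)-u(x)$, and let
\[ Q=\{p\in N_\rho;\,m_{x,u(x),p}\le m_h\text{ in }S\}.\]
This set is convex by LMP. For $p\in Q$, either $m_{x,u(x),p}$ or a downward shift of it touches $u$ from below at a point of $S$. So $|Q|\le C|Yu(S)|\le C|\E|$.

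Let $\nu$ be a unit vector, let $x_1\in\partial S$ maximize $\nu\cdot q$ over $\overline S$, and put $\nu'=Dq(x_1)^T\nu$. The set $\partial u(x_1)-Dm_h(x_1)$ contains $\tau_1\nu'$ for some $\tau_1\ge0$. Otherwise a separating hyperplane gives a direction at $x_1$ in which $u-m_h$ strictly decreases and $\nu\cdot q$ strictly increases, contrary to the choice of $x_1$.

Let $m^\tau$ have value $u(x_1)$ and slope $Dm_h(x_1)+\tau\nu'$ at $x_1$. Then $m^0=m_h$, and $m^{\tau_1}\le u$ by \eqref{eq:locglob}. Choose $\tau\in(0,\tau_1]$ with $m^\tau(x)=u(x)$. By LMP, $m^\tau\le m_h$ in $S$, so $Dm^\tau(x)\in Q$. Lemma \ref{lem:space} at $x_1$, and \eqref{eq:mixed}, give
\[ \tau\,\nu\cdot(q(x_1)-q(x))\ge H/2,\qquad Dm^\tau(x)-Dm_h(x)=\tau(\nu+o(1)).\]
Taking $\nu=\pm e_i$ shows that $Dm_h(x)\in Q$. Put $K=(q(S)-q(x))^\circ$. By convexity,
\begin{equation}\label{eq:polar}
 Q-Dm_h(x)\text{ contains a point }\tfrac H2(k+o(1)|k|)\text{ for each }k\in K.
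\end{equation}

\textit{Step 3. [Lower bound and depth]} Put $a_i=1/(2nr_i)$, so that $\pm a_ie_i\in K$. Let $k\in K$ be nonzero, with $|k_j|=\max_i|k_i|$. The unit vectors $k/|k|$ and $e_i$, $i\ne j$, have determinant at least $n^{-1/2}$ in absolute value. Applying \eqref{eq:polar} to $k$ and to $a_ie_i$, $i\ne j$, gives $|Q|\ge cH^n|k_j|/(a_j|\E|)$. Therefore
\[ |k_j|/a_j\le L:=C|\E|^2/H^n.\]
The choice $x=x_0$, $k=a_je_j$ gives $|\E|\ge ch^{n/2}$ and, with Step 1, proves (2).

A convex combination of $k$ with $a_je_j$ or $-a_je_j$ has $j$-th component zero, while the other components are divided by $1+|k_j|/a_j\le1+L$. Removing the largest remaining component repeatedly, we find $|k_i|\le L(1+L)^{n-1}a_i$ for every $i$. If $x\in S_{h/2}$, then $H\ge h/4$ and $L\le C$. So $K\subset C\E^\circ$, which means that $x$ is $c$-deep. This proves (1).

By (1) and $q(S)\subset2n\E$ we have $(1+c)q(S_{h/2})\subset q(S_h)$. Since $Dq=I+o(1)$, halving $h$ reduces $\sup_{S_h}|x-x_0|$ by a fixed factor. This proves (3).
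\end{proof}

\begin{lemma}\label{lem:c1}
The set $\Omega_s$ is open, $u\in C^1(\Omega_s)$, and $Yu$ is injective near $\bar x$.
\end{lemma}
\begin{proof}
Lemma \ref{lem:sections}(3) gives strict $g$-convexity near $\bar x$. Two supports with the same $y$ are ordered and hence equal, which gives the injectivity.

Suppose $\partial u(x_0)$ has width $c_0>0$ in a direction $\xi$. Choose $m_0$ so that its slope maximizes $p\cdot\xi$ over $\partial u(x_0)$. The directional derivatives of $u-m_0$ at $x_0$ along $\xi$ and $-\xi$ are $0$ and $c_0$. Given $\delta>0$, we thus have $x_0+t\xi\in S_{\delta t}$ for small $t$. Since $x_0$ is $c$-deep, $S_{\delta t}$ also contains the point $x_t$ with $q(x_t)=-cq(x_0+t\xi)$. Now $(x_t-x_0)/t\to-c\xi$ as $t\to0$, so $cc_0\le2\delta$. This is false for small $\delta$. Hence $u$ is differentiable near $\bar x$ and, being semiconvex, is $C^1$ there.
\end{proof}

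\subsection{Normalization}

We now know that $f$ is continuous near $\bar x$. Denote the unique support at $x$ by $\mathsf s_x$, so $m_0=\mathsf s_{x_0}$. Take $S=S_{2h}(x_0)$ with its coordinates $q$ and semi-axes $r_i$. Since $D(u-m_0)=o(1)$ in $\B$, we have $h/r_n=o(1)$.

By Lemma \ref{lem:sections}(1) we may multiply the $r_i$ by a common factor in $[c,C]$ so that $R=\operatorname{diag}(r_i)$ satisfies
\[ f(\bar x)\,|\det E|\,(\det R)^2=h^n,\]
with $E$ evaluated at the support at $\bar x$. We use the variable $X=R^{-1}q(x)$, and likewise $X'$ corresponds to $x'$. The image $\Sigma$ of $S$ is convex and $B_c\subset\Sigma\subset B_C$. By Lemma \ref{lem:sections}(1) we can fix $\kappa\geq c$ so that the image of $S_h$ lies in $\Sigma_0$, where
\[ \Sigma_0=(1-2\kappa)\Sigma,\qquad\Sigma_1=(1-\kappa)\Sigma.\]
Let $m^P$ have value $u(x_0)$ and slope $Du(x_0)+hR^{-1}P$ at $x_0$. Define
\[ v(X)=\frac{u(x)-m_0(x)}h,\qquad b(X,P)=\frac{m^P(x)-m_0(x)}h.\]
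Then $b(0,\cdot)=b(\cdot,0)=0$. Let $TX$ be the $P$ for which $m^P$ is a shift of $\mathsf s_x$. The map $T$ is continuous and injective.

\begin{lemma}\label{lem:norm}
There are $\epsilon=o(1)$ and a set $\mathcal G$, with $T(\Sigma_1)\subset\mathcal G\subset B_{C_1}$ and $C_1\le C$, such that the following hold.
\begin{enumerate}
\item[(N1)] $v\ge0=v(0)$, and $v\ge7/8$ in $\Sigma\setminus\Sigma_0$. The functions $v$ and $b(\cdot,P)$, $P\in\mathcal G$, are $C$-Lipschitz in $\Sigma_1$, and there
\[ b(X',P)\ge b(X,P)+D_Xb(X,P)\cdot(X'-X)-\epsilon.\]
\item[(N2)] $(1-\epsilon)|F|\le|T(F)|\le(1+\epsilon)|F|$ for Borel $F\subset\Sigma_1$. For $X,X'\in\Sigma_1$,
\[ \big|h^{-1}(\mathsf s_x-m_0)(x')-v(X)-b(X',TX)+b(X,TX)\big|\le\epsilon.\]
In particular $v(X')-v(X)\ge b(X',TX)-b(X,TX)-\epsilon$.
\item[(N3)] $|b_{X_iP_j}-\delta_{ij}|\le\epsilon\,r_i/r_j$ in $\Sigma\times B_{C_1}$.
\item[(N4)] There is a compact $\mathcal Y\subset\mathcal G$ with $|\mathcal Y|\ge c$ and $b\le1/100$ in $\Sigma\times\mathcal Y$.
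\item[(N5)] Let $X\in\Sigma_0$, let $K_1,K_2,K_3\subset\mathcal G$ be nonempty and compact, and let $\lambda_j\ge0$ have sum $1$. There is a compact set $K$ with
\[ |K|^{1/n}\ge(1-\epsilon)\sum\lambda_j|K_j|^{1/n}\]
such that for each $\hat P\in K$ there are $P_j\in K_j$ satisfying, for all $X'\in\Sigma$,
\[ b(X',\hat P)-b(X,\hat P)\le\sum\lambda_j[b(X',P_j)-b(X,P_j)]+\epsilon.\]
Moreover $\hat P\in T(\Sigma_0)$ if $\min_{\partial\Sigma_0}[v-b(\cdot,\hat P)]>v(X)-b(X,\hat P)+\epsilon$.
\end{enumerate}
\end{lemma}
\begin{proof}
Points corresponding to $\Sigma_1$ are $c$-deep, so their supports satisfy \eqref{eq:harnack}. By \eqref{eq:shift}, $m_{2h}-m_0=h(2+o(1))$ and $D(m_{2h}-m_0)=O(h)$. Hence $v$ is $C$-Lipschitz in $\Sigma_1$, and $m^{TX}$ is a shift of $\mathsf s_x$ by $O(h)$. With \eqref{eq:shift} this gives the second part of (N2). The first part follows from the equation, $Y_p=E^{-1}$, and the choice of $\det R$.

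Fix $\Lambda\ge3$ with $b(\cdot,TX)\le\Lambda$ in $\Sigma$ for all $X\in\Sigma_1$. Let $\mathcal G$ consist of those $P$ for which $Dm^P(x_0)\in N_\rho$ and $b(\cdot,P)\le\Lambda$ in $\Sigma$. For such $P$, \eqref{eq:harnack} bounds $b(\cdot,P)$ in $\Sigma$, its gradient in $\Sigma_1$, and in particular $P=D_Xb(0,P)$. Lemma \ref{lem:space} and the choice of $\kappa$ now give (N1). Property (N3) is \eqref{eq:mixed} in the new variables. For (N4), Lemma \ref{lem:sections}(2) gives a compact convex set of measure at least $c$ that contains $0$ and on which $b\le3$. Dilate it by the factor $1/400$ and apply Lemma \ref{lem:slope}.

For (N5), let $\tilde m^P$ be the shift of $m^P$ through $(x,m_0(x))$ and put $\pi(P)=D\tilde m^P(x)$. Thus
\[ Y(x,m_0(x),\pi(P))=Y(x_0,u(x_0),Du(x_0)+hR^{-1}P).\]
All slopes involved are $Du(\bar x)+o(1)$, because $h/r_n=o(1)$. So $\pi$ is a diffeomorphism whose Jacobian is constant up to a factor $1+o(1)$. The set $K=\pi^{-1}(\sum\lambda_j\pi(K_j))$ has the required volume by the Brunn--Minkowski inequality.

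Suppose $\pi(\hat P)=\sum\lambda_j\pi(P_j)$. Since $|\tilde m^{P_j}-m_0|\le Ch$ in $S$, Lemma \ref{lem:slope} gives $\tilde m^{\hat P}\le\sum\lambda_j\tilde m^{P_j}+o(1)h$ there. By \eqref{eq:harnack} also $|\tilde m^{\hat P}-m_0|\le Ch$ in $S$. For $P=P_j$ and $P=\hat P$, \eqref{eq:shift} then gives
\[ h^{-1}(\tilde m^P-m_0)(x')=b(X',P)-b(X,P)+o(1),\]
which proves the inequality in (N5). Finally, some shift of $m^{\hat P}$ by $O(h)$ touches $u$ from below on the set corresponding to $\overline\Sigma_0$. The contact point minimizes $v-b(\cdot,\hat P)$ up to $o(1)$. Under the stated condition it is an interior point, and so $\hat P\in T(\Sigma_0)$ by \eqref{eq:locglob}.
\end{proof}

\section{Interior estimate for second differences}\label{sec:key}

We keep the normalization of Lemma \ref{lem:norm} and put $G=T(\Sigma_0)$. For $X\in\ell\mathbf Z^n$ let $\mathcal C_X=X+[-\ell/2,\ell/2)^n$. Let $\mathcal L$ be the set of $X\in\ell\mathbf Z^n$ for which $\mathcal C_X$ meets $\Sigma_0$. We first replace $v$ by the solution of a transport problem from $\mathcal L$ to $G$.

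\begin{lemma}\label{lem:discrete}
For each $\eta>0$ there is $\ell\in(0,\eta)$ such that, when $d$ is small enough, there are a $C$-Lipschitz function $a$ on $\Sigma_1$ and Borel sets $K_X\subset G$, $X\in\mathcal L$, with these properties.
\begin{enumerate}
\item $a(0)=0$, $|a-v|\le\eta$ in $\overline\Sigma_0$, and $a\le v+\eta$ in $\Sigma_1$.
\item $|K_X|=|T(\mathcal C_X\cap\Sigma_0)|$, and for $P\in K_X$ and $X'\in\Sigma_1$,
\[ a(X')-a(X)\ge b(X',P)-b(X,P).\]
\item For $\delta>0$, the set of $P\in G$ that satisfy this inequality up to an error $\delta$ for all $X'\in\mathcal L$ has measure at most $|K_X|+C\ell^{-n-1}\delta$.
\end{enumerate}
\end{lemma}
\begin{proof}
\textit{Step 1. [Construction]} Let $X\ne X'$ lie in $\mathcal L$, and let $j$ be the first index with $X_j\ne X'_j$. Since $r_i\le r_j$ for $i\ge j$, (N3) gives
\[ \partial_{P_j}[b(X',P)-b(X,P)]=X'_j-X_j+O(\epsilon).\]
This has absolute value at least $\ell/2$ when $d$ is small. By Fubini's theorem, for all $\beta\in\R$ and $\delta\ge0$,
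\begin{equation}\label{eq:twist}
 |\{P\in B_{C_1};\,|b(X',P)-b(X,P)-\beta|\le\delta\}|\le C\delta/\ell.
\end{equation}

Let $\mu(F)=|T(F\cap\Sigma_0)|$. For $a:\mathcal L\to\R$ put $a^*(P)=\max_{\mathcal L}[b(\cdot,P)-a]$ and
\[ \mathcal J(a)=\sum_{X\in\mathcal L}\mu(\mathcal C_X)a(X)+\int_Ga^*(P)\,dP.\]
The weights are positive and sum to $|G|$. So $\mathcal J$ is invariant under adding constants and coercive modulo constants. Take a minimizer with $a(0)=0$, and let $K_X$ be the set of $P\in G$ for which the maximum defining $a^*(P)$ is attained at $X$. By \eqref{eq:twist} these sets overlap in null sets. Hence $\mathcal J$ is differentiable, with partial derivatives $\mu(\mathcal C_X)-|K_X|$, and these vanish.

Each $K_X$ is nonempty, so $a(X')=\sup_{P\in G}[b(X',P)-a^*(P)]$ extends $a$ to a $C$-Lipschitz function on $\Sigma_1$, and (2) holds. A point of the set in (3) lies in some $K_{X'}$. If $X'\ne X$, it lies in the set \eqref{eq:twist} with $\beta=a(X')-a(X)$. As $\mathcal L$ has at most $C\ell^{-n}$ points, (3) follows.

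\textit{Step 2. [Closeness to $v$]} Put $\Delta(X)=a(X)+a^*(TX)-b(X,TX)\ge0$. The inequality $\mathcal J(a)\le\mathcal J(v|_{\mathcal L})$, the Lipschitz bounds, and (N2) give
\[ \int_{\Sigma_0}\Delta\,d\mu\le C(\ell+\epsilon).\]
With $p(X)=D_Xb(X,TX)$, properties (N1) and (N2) give, for $X,X'\in\Sigma_0$,
\begin{align*}
 a(X')&\ge a(X)+p(X)\cdot(X'-X)-\Delta(X)-\epsilon,\\
 v(X')&\ge v(X)+p(X)\cdot(X'-X)-2\epsilon.
\end{align*}
Consider any sequence of normalized problems with $\ell\to0$ and $\epsilon/\ell\to0$. Along a subsequence the convex sets $\Sigma_0$ converge, the Lipschitz functions $a,v$ converge uniformly, and $\Delta\to0$ almost everywhere. At almost every $X$, a limit point of the bounded vectors $p(X)$ is a subgradient of both limit functions. The limits therefore have the same gradient almost everywhere. Both vanish at $0$, so they coincide.

It follows that $|a-v|\le\eta/2$ in $\overline\Sigma_0$ if first $\ell$ and then $d$ are chosen small. Finally, for $X\in\Sigma_0$ and $X'\in\Sigma_1$,
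\[ b(X',TX)-a^*(TX)\le b(X',TX)-b(X,TX)+a(X)\le v(X')+\eta/2+\epsilon,\]
which completes the proof of (1).
\end{proof}

The next lemma is our substitute for Pogorelov's estimate. It concerns
\[ \Theta(x,r):=\max_{\overline B_r(x)}(u-\mathsf s_x).\]

\begin{lemma}\label{lem:key}
There are $C_0,t_0>0$ such that for each $t\in(0,t_0)$ the following holds when $d$ is small enough. If $B_r(x_0)\subset S_{2h}(x_0)$, then
\[ \Theta(x_0,tr)\le\frac18\sup_{x\in S_{2h}(x_0)}\Theta(x,2tr)+C_0t^2h.\]
\end{lemma}
\begin{proof}
The parameters are chosen in the following order. Given $t$, let $\eta$ be a small fixed multiple of $t^2$ and take $\ell$ from Lemma \ref{lem:discrete}. Then take $d$ so small that $\epsilon$ is negligible compared with any quantity depending only on $t$ and $\ell$. The constants $C,c$ are independent of $t$.

\textit{Step 1. [An approximate translation]} Take the $X$-coordinates of a point at which $\Theta(x_0,tr)$ is attained, and round each coordinate towards zero to obtain $\Xi\in\ell\mathbf Z^n$. The hypothesis implies $r\le Cr_n$. So
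\begin{equation}\label{eq:xi}
 |R\Xi|\le\tfrac32tr,\qquad|\Xi|\le Ct,\qquad\Theta(x_0,tr)\le h(v(\Xi)+C\ell).
\end{equation}
In particular $r_i|\Xi_i|\le Cr_j$ for all $i,j$. Integrating (N3), we get for $P\in\mathcal G$
\begin{equation}\label{eq:trans}
 b(X\pm\Xi,P)=b(X,P)\pm\Xi\cdot P+O(\epsilon).
\end{equation}
Write $\delta^2v(X)=v(X+\Xi)+v(X-\Xi)-2v(X)$. For $t_0$ small, $X\pm\Xi\in\Sigma_1$ whenever $X\in\overline\Sigma_0\cup\mathcal L$. Split $hv$ as $(u-\mathsf s_x)+(\mathsf s_x-m_0)$. By (N2) and \eqref{eq:trans},
\begin{equation}\label{eq:dd}
 -C\epsilon\le\tfrac12\delta^2v(X)\le h^{-1}\Theta(x,2tr)+C\epsilon\quad\text{in }\overline\Sigma_0.
\end{equation}
Put $M=t^2+\max_{\overline\Sigma_0}\frac12\delta^2v$, so that $t^2/2\le M\le C$. By \eqref{eq:xi} and \eqref{eq:dd} it suffices to prove
\begin{equation}\label{eq:goal}
 v(\Xi)\le M/25+Ct^2.
\end{equation}

\textit{Step 2. [Contact points]} Let $\bar a=\frac12[a(\cdot+\Xi)+a(\cdot-\Xi)]$, and for $P\in\mathcal Y$ put
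\[ \Psi_P=\bar a-a-2M[a-b(\cdot,P)].\]
By Lemma \ref{lem:discrete}(1), (N1), and (N4),
\begin{align*}
 \Psi_P(0)&\ge\tfrac12v(\Xi)-\eta\ge-\eta,\\
 \Psi_P&\le\tfrac12\delta^2v-2Mv+M/50+C\eta\quad\text{on }\overline\Sigma_0\cup\mathcal L.
\end{align*}
Consequently
\begin{equation}\label{eq:slack}
 \Psi_P\le\Psi_P(0)-M/4\quad\text{at points of $\overline\Sigma_0\cup\mathcal L$ where }v\ge3/4.
\end{equation}
Let $\mathcal Y_X$ be the compact set of $P\in\mathcal Y$ for which $\Psi_P|_{\mathcal L}$ attains its maximum at $X$. Call $X$ a contact point if $\mathcal Y_X\ne\emptyset$. At a contact point $v(X)<3/4$, so $B_c(X)\subset\Sigma_0$ by (N1). In particular $\mathcal C_X$ and $\mathcal C_{X\pm\Xi}$ lie in $\Sigma_0$. The inequality $\Psi_P(X)\ge\Psi_P(0)$ and the Lipschitz bound for $v$ give
\begin{equation}\label{eq:contact}
 \delta^2v\ge v(\Xi)-M/25-C\eta\quad\text{in }\mathcal C_X.
\end{equation}

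\textit{Step 3. [The sets $\mathcal Y_X$ are small]} Let $X$ be a contact point and put $\lambda=2M/(1+2M)$. Then $\lambda\ge ct^2$, $1-\lambda\ge c$, and
\begin{equation}\label{eq:comb}
 a=(1-\lambda)\bar a+\lambda b(\cdot,P)-(1-\lambda)\Psi_P.
\end{equation}
Choose compact subsets of $K_{X+\Xi}$ and $K_{X-\Xi}$, each of measure at least $(1-2\epsilon)\ell^n$. Apply (N5) at $X$ to these two sets and $\mathcal Y_X$, with weights $\frac{1-\lambda}2,\frac{1-\lambda}2,\lambda$. Let $\hat P$ be a point of the resulting set $K$, obtained from $P_+,P_-,P$.

For $X'\in\mathcal L\cup\partial\Sigma_0$, Lemma \ref{lem:discrete}(2) and \eqref{eq:trans} give
\[ a(X'\pm\Xi)-a(X\pm\Xi)\ge b(X',P_\pm)-b(X,P_\pm)-C\epsilon.\]
Combining this with \eqref{eq:comb} and (N5), we obtain
\[ a(X')-a(X)\ge b(X',\hat P)-b(X,\hat P)+(1-\lambda)[\Psi_P(X)-\Psi_P(X')]-C\epsilon.\]
For $X'\in\partial\Sigma_0$ the term containing $\Psi_P$ is at least $ct^2$, by \eqref{eq:slack}. Since $|a-v|\le\eta$, the last part of (N5) shows that $\hat P\in G$. For $X'\in\mathcal L$ that term is nonnegative. So Lemma \ref{lem:discrete}(3) gives $|K|\le(1+\epsilon)\ell^n+C\ell^{-n-1}\epsilon$. The volume bound in (N5) now yields
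\[ (1-\lambda)\ell+\lambda|\mathcal Y_X|^{1/n}\le\ell+C(\ell)\epsilon.\]
Hence $|\mathcal Y_X|\le(2\ell)^n$ when $d$ is small.

\textit{Step 4. [Integration]} The sets $\mathcal Y_X$ cover $\mathcal Y$, so there are at least $c\ell^{-n}$ contact points. Thus \eqref{eq:contact} holds on a subset of $\Sigma_0$ of measure at least $c$. Elsewhere $\delta^2v\ge-C\epsilon$ by \eqref{eq:dd}. On the other hand, $v$ is Lipschitz and $\Sigma_0$ is convex, so
\[ \int_{\Sigma_0}\delta^2v=\Big(\int_{\Sigma_0+\Xi}-\int_{\Sigma_0}\Big)[v-v(\cdot-\Xi)]\le C|\Xi|\,|\Sigma_0\triangle(\Sigma_0+\Xi)|\le Ct^2.\]
This proves \eqref{eq:goal}.
\end{proof}

\section{$C^{1,\gamma}$ regularity}

\begin{proof}[Proof of Theorem \ref{thm:1}]
We showed in Lemma \ref{lem:c1} that $\Omega_s$ is open. Let $\bar x\in\Omega_s$ and $\gamma\in(0,1)$. Fix $t<\min\{t_0,1/2\}$ with $C_0t^{1-\gamma}\le1/2$, and then fix $d$ as in Lemma \ref{lem:key}. For small $s>0$ and a constant $K$ to be chosen, put
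\[ W(s)=\sup\{\Theta(x,s);\,|x-\bar x|\le d'/2+Ks^\sigma\}.\]
Take $x_0$ in this ball and set $r=s/t$ and $h=\Theta(x_0,r)$. Then $0<h\le Cr$ and $B_r(x_0)\subset S_{2h}(x_0)$. By Lemma \ref{lem:sections}(3), this section lies within distance $C_d(2Cs/t)^\sigma$ of $x_0$. Choose $K$ so that $K(2^\sigma-1)\ge C_d(2C/t)^\sigma$. Then the section is contained in the ball defining $W(2s)$, and Lemma \ref{lem:key} gives
\[ W(s)\le\tfrac18W(2s)+C_0t^2W(s/t)\quad\text{for }s\le s_0,\]
with some $s_0>0$. The function $\widetilde W(s)=s^{-1-\gamma}W(s)$ therefore satisfies
\[ \widetilde W(s)\le\tfrac12\widetilde W(2s)+\tfrac12\widetilde W(s/t).\]
By induction over dyadic intervals, $\widetilde W$ is bounded on $(0,s_0]$ by its supremum over $[s_0,s_0/t]$. The supports are uniformly $C^2$, so
\[ |u(x')-u(x)-Du(x)\cdot(x'-x)|\le C'|x'-x|^{1+\gamma}\]
for $x,x'$ near $\bar x$. Hence $u$ is $C^{1,\gamma}$ near $\bar x$.
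\end{proof}

\section{$C^{2,\alpha}$ regularity}

In $\Omega_s$ define the continuous functions
\[ \sA(x)=g_{xx}(x,Y,Z),\qquad\sB(x)=f(x)|\det E(x,Y,Z)|,\]
where $Y,Z$ are evaluated at $(x,u(x),Du(x))$. The following standard fact is proved in Appendix \ref{app}, where only $g\in C^2$ is needed.

\begin{lemma}\label{lem:visc}
In $\Omega_s$, $u$ is a viscosity solution of $\det[D^2u-\sA]=\sB$. That is, let $\varphi\in C^2$ and $W=D^2\varphi(x)-\sA(x)$. If $\varphi$ touches $u$ from above at $x$, then $W\ge0$ and $\det W\ge\sB(x)$. If $\varphi$ touches $u$ from below at $x$ and $W>0$, then $\det W\le\sB(x)$.
\end{lemma}

\subsection{Perturbation lemmas}

We use the following classical result of Pogorelov and Cheng--Yau; see \cite[Chapter 3]{F}. Let $G$ be open and convex with $B_c\subset G\subset B_1$. Then $\det D^2v_0=1$ has a convex solution $v_0\in C^\infty(G)\cap C(\overline G)$ vanishing on $\partial G$. Both $\sup|v_0|$ and each norm $\|v_0\|_{C^k(B_{c/2})}$ are bounded in terms of $n,c,k$.

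In this subsection $w\in C(\overline B_1)$ is a viscosity solution of $\det[D^2w-\overline\sA]=\overline\sB$ in $B_1$, and for some $L\ge2$
\begin{equation}\label{eq:L}
 w(0)=0,\qquad w\le L\text{ in }B_{1/L},\qquad w\ge1/L\text{ on }\partial B_1.
\end{equation}

\begin{lemma}\label{lem:compare}
There are $c,C$ depending only on $n,L$ with the following property. If $|\overline\sA|+|\overline\sB-1|\le\omega$ for a number $\omega\in(0,c]$, then there is a smooth convex $v$ in $B_c$ with $\det D^2v=1$, $\|v\|_{C^5(B_c)}\le C$, and $|w-v|\le C\omega$ in $B_c$.
\end{lemma}
\begin{proof}
The function $w_+=w+\frac\omega2|X|^2$ is convex, since every $C^2$ function touching it from above has nonnegative Hessian at the contact point. By \eqref{eq:L}, the convex set $G=\{w_+<\frac1{2L}\}$ is compactly contained in $B_1$ and contains a ball $B_c$. Let $v_0$ be as above and put
\[ v=\frac1{2L}+v_0,\qquad\varphi_\pm=\frac1{2L}+(1\mp2\omega)v_0\pm\omega(2-|X|^2).\]
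Then $\varphi_-\le w\le\varphi_+$ on $\partial G$. In $G$ we have
\[ D^2\varphi_--\overline\sA\ge(1+2\omega)D^2v_0,\qquad D^2\varphi_+-\overline\sA\le(1-2\omega)D^2v_0.\]
Since $|\overline\sB-1|\le\omega$, the viscosity inequalities exclude an interior maximum of $\varphi_--w$ or of $w-\varphi_+$. So $\varphi_-\le w\le\varphi_+$ in $G$.
\end{proof}

\begin{lemma}\label{lem:iterate}
Let $\beta\in(0,1)$. There are $\epsilon_0,C>0$ depending only on $n,L,\beta$ with the following property. Suppose $|\overline\sA(X)|+|\overline\sB(X)-1|\le\omega(|X|)$, where $\omega$ is nondecreasing, positive on $(0,1]$, and $\omega(1)+\int_0^1\omega(s)s^{-1}ds\le\epsilon_0$. Then there is a quadratic polynomial $p$, with coefficients bounded by $C$, such that $\sup_{B_r}|w-p|\le Cr^2\varpi(r)$ for $r\le1/C$, where
\[ \varpi(r)=r^\beta+\int_0^r\frac{\omega(s)}s\,ds+r^\beta\int_r^1\frac{\omega(s)}{s^{1+\beta}}\,ds.\]
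\end{lemma}
\begin{proof}
Let $p_0$ be the second order Taylor polynomial at $0$ of the function in Lemma \ref{lem:compare}. Then $\det D^2p_0=1$ and $2K^{-1}I\le D^2p_0\le\frac12KI$ for some $K=K(n,L)$. Moreover $|w-p_0|\le\eta_0s_0^2$ in $B_{s_0}$, with $\eta_0=C\omega(1)s_0^{-2}+Cs_0$. We can make $\eta_0$ as small as we wish by choosing first $s_0$ and then $\epsilon_0$ small.

Put $s_k=s_0\tau^k$, with $\tau$ to be chosen. Suppose $p_k$ is quadratic and
\[ \det D^2p_k=1,\qquad K^{-1}I\le D^2p_k\le KI,\qquad|w-p_k|\le\eta_ks_k^2\text{ in }\overline B_{s_k},\]
with $\eta_k\le1/(8K)$. The function
\[ w_k(X)=s_k^{-2}[w(s_kX)-Dp_k(0)\cdot s_kX]\]
is within $2\eta_k$ of $\bar p_k(X)=\frac12D^2p_kX\cdot X$ in $\overline B_1$. So it satisfies \eqref{eq:L} with $L=4K$, and Lemma \ref{lem:compare} gives $v_k$ with $|w_k-v_k|\le C\omega(s_k)$ in $B_c$.

Since $\det D^2v_k=\det D^2\bar p_k$, the difference $v_k-\bar p_k$ solves a linear uniformly elliptic equation whose coefficients are bounded in $C^3$. The interior Schauder estimates give
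\[ \|v_k-\bar p_k\|_{C^3(B_{c/2})}\le C(\eta_k+\omega(s_k)).\]
Let $p_{k+1}$ be the second order Taylor polynomial of $v_k$ at $0$, transformed back in the same way as $w_k$. Then $\det D^2p_{k+1}=1$ and
\begin{equation}\label{eq:increments}
 \sum_{j=0}^2s_k^{j-2}|D^j(p_{k+1}-p_k)(0)|\le C(\eta_k+\omega(s_k)).
\end{equation}
In $\overline B_{s_{k+1}}$ we have $|w-p_{k+1}|\le[C\tau\eta_k+C\tau^{-2}\omega(s_k)]s_{k+1}^2$. Fix $\tau<c/2$ with $C\tau\le\tau^\beta\le1/2$. We may then take
\[ \eta_{k+1}=\tau^\beta\eta_k+C\omega(s_k).\]
Thus $\sum_k(\eta_k+\omega(s_k))\le C(\eta_0+\epsilon_0)$. When this is small, \eqref{eq:increments} shows that the inductive hypotheses persist for all $k$. The recursion also gives $\sum_{j\ge k}(\eta_j+\omega(s_j))\le C\varpi(s_k)$. By \eqref{eq:increments} the $p_k$ converge to a polynomial $p$ with the stated property.
\end{proof}

\subsection{Proof of the second derivative results}

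\begin{proof}[Proof of Theorem \ref{thm:2}]
Fix $\bar x\in\Omega_s$, and fix $d$ with $\overline\B\subset\Omega_s$ for which Lemma \ref{lem:sections} holds. Constants may now depend on $d$, but not on $h$ or on $x_0\in B_{d'}(\bar x)$.

\textit{Step 1. [Sections are nearly round]} By Theorem \ref{thm:1}, the ellipsoid $\E$ of $S_h(x_0)$ has $r_n\ge c_\gamma h^{1/(1+\gamma)}$ for each $\gamma<1$. Also $r_1r_n^{n-1}\le Ch^{n/2}$. Put $\delta=\alpha/20$ and take $\gamma$ close to $1$. For small $h$,
\[ h^{1/2+\delta}\le r_n\le r_1\le\bar r:=h^{1/2-\delta}.\]
By the choice of $\delta$, both $\bar r^{\,1+\alpha}/r_n$ and $\bar r^{\,2+\alpha/2}/h$ tend to zero with $h$. Since $g\in C^{2,\alpha}$, we have $q(x)=x-x_0+O(|x-x_0|^{1+\alpha})$. So Lemma \ref{lem:sections}(1) holds in the original coordinates, in the form
\begin{equation}\label{eq:linear}
 x_0+c\E\subset S_h(x_0)\subset x_0+3n\E.
\end{equation}

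\textit{Step 2. [Rescaling]} Let $R$ be the positive symmetric matrix with $RB_1=3n\E$. Put $\bar h=(\sB(x_0)(\det R)^2)^{1/n}$, which is comparable to $h$. With $x=x_0+RX$ define
\[ w(X)=\bar h^{-1}\big[u(x)-u(x_0)-Du(x_0)\cdot RX-\tfrac12\sA(x_0)RX\cdot RX\big].\]
As $D^2m_0(x_0)=\sA(x_0)$, we have $w=(u-m_0)/\bar h+O(\bar r^{\,2+\alpha}/h)$ in $\overline B_1$. By \eqref{eq:linear}, $w$ satisfies \eqref{eq:L} with $L$ independent of $x_0$ and of small $h$. By Lemma \ref{lem:visc}, it is a viscosity solution with
\[ \overline\sA=\bar h^{-1}R[\sA(x)-\sA(x_0)]R,\qquad\overline\sB=\sB(x)/\sB(x_0).\]
Theorem \ref{thm:1} gives $Du\in C^{1/2}(\overline\B)$. So $\sA\in C^{\alpha/2}$, and $\sB$ has a Dini modulus of continuity $\omega_\sB$. We may take
\[ \omega(s)=Ch^{-1}\bar r^{\,2+\alpha/2}s^{\alpha/2}+C\omega_\sB(C\bar rs).\]
Both $\omega(1)$ and $\int_0^1\omega(s)s^{-1}ds$ tend to zero with $h$.

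\textit{Step 3. [Conclusion]} Fix $\beta\in(\alpha,1)$, and fix $h$ so small that Lemma \ref{lem:iterate} applies for every $x_0$. With $h$ fixed, $R$ and $R^{-1}$ are bounded uniformly in $x_0$. So at each $x_0$ near $\bar x$, $u$ has a second order Taylor expansion with remainder at most $Cr^2\varpi(Cr)$ in $B_r(x_0)$. Since $\varpi(r)\to0$, comparing the expansions at nearby points shows that $u$ is $C^2$ near $\bar x$, with
\begin{equation}\label{eq:modulus}
 |D^2u(x)-D^2u(x')|\le C\varpi(C|x-x'|).
\end{equation}
Thus $u\in C^2(\Omega_s)$. If $\psi\in C^\alpha_{\rm loc}$, then $\sA,\sB\in C^\alpha(\overline\B)$, because $Du$ is now known to be Lipschitz. We repeat the argument with $\omega(s)=C(h^{-1}\bar r^{\,2+\alpha}+\bar r^{\,\alpha})s^\alpha$. Then $\varpi(r)\le Cr^\alpha$, and \eqref{eq:modulus} gives $u\in C^{2,\alpha}_{\rm loc}(\Omega_s)$.

Conversely, suppose $u$ is $C^2$ near a point $x\in\Omega$. The equation and the area formula give $\det DYu(x)\ne0$. By \eqref{eq:jac} below, the nonnegative matrix $D^2(u-\mathsf s_x)(x)$ is nonsingular. Hence $x\in\Omega_s$.
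\end{proof}

\appendix
\section{Proof of the viscosity inequalities}\label{app}

We prove Lemma \ref{lem:visc}. For $\varphi\in C^2$ write $Y\varphi=Y(\cdot,\varphi,D\varphi)$, and similarly $Z\varphi$. Differentiating the identities $g=\varphi$ and $g_x=D\varphi$ gives
\begin{equation}\label{eq:jac}
 E\,DY\varphi=D^2\varphi-g_{xx}(\cdot,Y\varphi,Z\varphi).
\end{equation}
By adding a small multiple of $\pm|\cdot-x|^2$ we may assume the contact at $x$ is strict. We work in a small ball about $x$.

Suppose $\varphi$ touches from above. It lies above $\mathsf s_x$, so $W\ge0$. Put $\varphi_\tau=\varphi-\tau$ and $G_\tau=\{u>\varphi_\tau\}$, which shrinks to $x$ as $\tau\downarrow0$. A support of $u$ at a point of $G_\tau$ exceeds $\varphi_\tau$ at that point and is at most $\varphi_\tau$ on $\partial G_\tau$. So a downward shift of it touches $\varphi_\tau$ from below in $G_\tau$. Hence $Yu(G_\tau)\subset Y\varphi_\tau(G_\tau)$ and
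\[ \int_{G_\tau}f\le\int_{G_\tau}|\det DY\varphi_\tau|.\]
Divide by $|G_\tau|$, let $\tau\to0$, and use \eqref{eq:jac} to obtain $\sB(x)\le\det W$.

Suppose $\varphi$ touches from below and $W>0$. Put $\varphi_\tau=\varphi+\tau$ and $G_\tau=\{u<\varphi_\tau\}$. If the ball and $\tau$ are small, then $Y\varphi_\tau$ is injective. Also $\varphi_\tau-m$ is convex for each $g$-affine $m$ tangent to $\varphi_\tau$ at a point of $G_\tau$, by the continuity of $g_{xx}$. Such an $m$ exceeds $u$ at the point of tangency and is at most $u$ on $\partial G_\tau$. A downward shift of it touches $u$ from below in $G_\tau$, and is a support by \eqref{eq:locglob}. Hence $Y\varphi_\tau(G_\tau)\subset Yu(G_\tau)$, and in the limit $\det W\le\sB(x)$. \qed

\end{document}
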